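\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Pinning in higher codimension]{Pinning and depinning of elastic lines and manifolds in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

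\begin{document}
\begin{abstract}
We study a $d$-dimensional elastic lattice with displacements in $\R^n$, driven by a constant force through a smooth Gaussian random potential of strength $\sigma$. For $n\ge2$, which includes a flux line in three-dimensional space, the model has no comparison principle. We prove that the critical force, above which no metastable state survives, is positive and finite for all $d$, $n$ and $\sigma$, and that the motion is ballistic at large forces. For lines we show that at weak disorder the critical force is of exact order $\sigma^{4/3}$. This establishes the Larkin--Ovchinnikov law of collective pinning for lines of every codimension.
\end{abstract}
\maketitle

\section{Introduction and the main results}
\label{sec:intro}

This article is concerned with an elastic line or membrane that is dragged through a frozen random medium and can move in several directions. Unlike an interface, such an object can pass an obstacle sideways. We first show that it nevertheless has metastable states at small driving force, however weak the disorder is, and that it travels with positive speed at large force. For lines we then determine the order of the critical force.

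Fix $d,n\in\N$, a unit vector $\nu\in\R^n$, a disorder strength $\sigma>0$ and a force $F\ge0$. The displacements $u_i(t)\in\R^n$ obey the lattice system
\begin{equation}\label{eq:flow}
\dot u_i=\Delta u_i-\sigma\nabla V_i(u_i)+F\nu,\qquad i\in\Z^d,
\end{equation}
where $\Delta u_i=\sum_{j\sim i}(u_j-u_i)$ and $j\sim i$ means that $j$ and $i$ are nearest neighbors. The potentials $V_i\colon\R^n\to\R$ are independent, smooth, centered Gaussian fields with
$$
\E V_i(y)V_i(y')=\Gamma(y-y').
$$
We assume that $\Gamma\in C^\infty(\R^n)$, that $\Gamma(0)=1$, and that $\Gamma(y)=0$ for $|y|\ge1$. A flux line in a superconductor corresponds to $d=1$, $n=2$. Equation~\eqref{eq:flow} is the gradient flow of the formal energy
$$
H(u)=\frac12\sum_{\{i,j\}:\,i\sim j}|u_i-u_j|^2+\sum_i\big(\sigma V_i(u_i)-F\nu\cdot u_i\big).
$$

We call $u$ \emph{metastable} in $\Lambda\subset\Z^d$ if $H(u+\varphi)-H(u)\ge0$ for every $\varphi$ that has finite support in $\Lambda$ and satisfies $\max_i|\varphi_i|\le1/2$. A random field $u$, possibly defined on an enlarged probability space, is \emph{stationary} if the joint law of $(V_i,u_i)_{i\in\Z^d}$ is invariant under lattice shifts. A \emph{pinned state} is a stationary field with $\E|u_0|<\infty$ that is almost surely metastable in $\Z^d$. It is in particular a time-independent solution of~\eqref{eq:flow}. The \emph{critical force} is
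$$
F_c(\sigma):=\sup\{F\ge0:\text{ a pinned state exists}\}.
$$
Finally, a \emph{regular solution} is a stationary field of paths that solves~\eqref{eq:flow}, starts from $u(0)=0$, and satisfies $\int_0^t\E|\dot u_0|^2<\infty$ for all $t$. Regular solutions always exist, see Remark~\ref{rem:exist}.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $d$, $n$ and $\Gamma$, such that the following holds for all $\sigma>0$.
\begin{enumerate}[(i)]
\item A pinned state exists whenever $F\le C^{-1}\sigma\,\e^{-C/\sigma^2}\sqrt{\log(2+\sigma)}$.
\item Every regular solution satisfies
$$
\liminf_{t\to\infty}\frac{\E\,\nu\cdot u_0(t)}{t}\ge F-C\sigma\sqrt{\log(2+\sigma+F)}.
$$
If the right hand side is positive, there is no pinned state.
\end{enumerate}
\end{theorem}

For lines, both bounds can be improved until they match.

\begin{theorem}\label{thm:line}
Let $d=1$. There is a constant $C$, depending only on $n$ and $\Gamma$, such that the following holds for all $0<\sigma\le1$.
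\begin{enumerate}[(i)]
\item A pinned state exists whenever $F\le C^{-1}\sigma^{4/3}$.
\item Every regular solution satisfies
$$
\liminf_{t\to\infty}\frac{\E\,\nu\cdot u_0(t)}{t}\ge F-C\sigma^{4/3}\big(1+F\sigma^{-4/3}\big)^{2/3}.
$$
If the right hand side is positive, there is no pinned state.
\end{enumerate}
\end{theorem}

The proofs have two layers. The first is a count of discretized configurations, which limits how much any configuration can gain from the disorder. The second turns this count into a lower bound on the velocity, and into constructions of constrained minimizers whose constraints are not active. The theorems immediately give the following.

\begin{corollary}\label{cor}
For all $d,n\ge1$ and $\sigma>0$ we have $0<F_c(\sigma)<\infty$. Up to constant factors depending only on $d$, $n$ and $\Gamma$,
$$
F_c(\sigma)\asymp\sigma^{4/3}\quad\text{if $d=1$, $\sigma\le1$},\qquad
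F_c(\sigma)\asymp\sigma\sqrt{\log\sigma}\quad\text{if $\sigma\ge2$}.
$$
\end{corollary}

\begin{remark}
The critical force concerns the existence of metastable states. We do not prove that for small $F$ the solution started from $u=0$ is captured by one of them. For $d\ge2$ we do not obtain the order of $F_c$ at weak disorder.
\end{remark}

The law $F_c\asymp\sigma^{4/3}$ is the prediction of the collective pinning theory of Larkin and Ovchinnikov~\cite{LO} for a single line. It underlies the standard estimate of the critical current in a type-II superconductor~\cite{Blatter}. The heuristic is that a piece of length $L$ feels a random force $\sigma L^{-1/2}$ per site, which equals the elastic force $L^{-2}$ at the Larkin length $L=\sigma^{-2/3}$. The transverse motion of driven lines is studied in~\cite{EK}.

Rigorous work on pinning has dealt with interfaces, that is, with $n=1$. Dirr, Dondl and Scheutzow~\cite{DDS} proved pinning by non-negative obstacles. Dondl, Jesenko and Scheutzow~\cite{DJS} treated certain media of zero mean for $d=1$. Both arguments construct a supersolution and apply the comparison principle. Depinning was proved in~\cite{CDL,DS,BT}, and~\cite{FI} gives a recent criterion for ballistic motion together with further references. For $n\ge2$ the mixed second derivatives of $V_i$ take both signs, so~\eqref{eq:flow} is not order preserving and supersolutions are of no use. We know of no earlier proof that $F_c>0$ in this case. The new content of our theorems is the case $n\ge2$, although the proofs apply to $n=1$ as well.

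The closest quantitative results come from the physics literature. Fyodorov, Le Doussal, Rosso and Texier~\cite{FLRT} computed the mean number of equilibria for $d=n=1$ and derived from it an upper bound of Larkin order on the critical force. Fyodorov and Le Doussal~\cite{FL} define the critical force, as we do, by the disappearance of stable equilibria, and obtain an upper bound in the limit $n\to\infty$. The mean number of equilibria in that limit was determined rigorously in~\cite{BBM}. A mean number gives no lower bound on $F_c$. Ground states at $F=0$ are studied in every codimension in~\cite{DEHP}.

Our starting point is the argument of Dondl and Scheutzow~\cite{DS}. They sum an exponential weight over all discretized interfaces, and control the sum by the fact that a lattice function is determined by its Laplacian up to boundary terms. We observe that this count does not need an order structure, that it can be run on the Larkin scale, and that counts of the same kind also help to \emph{construct} pinned states. From~\cite{DDS} we borrow the idea of placing strong obstacles along a Lipschitz surface. The invariance of the disorder under shears, which we use repeatedly, is a standard tool, see for example~\cite{DEHP}.

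Section~\ref{sec:count} contains the counting estimates, and section~\ref{sec:evol} derives parts (ii) of both theorems from them. Pinned states in arbitrary dimension are constructed in section~\ref{sec:pin}, and pinned lines at the Larkin force in section~\ref{sec:line}. Section~\ref{sec:conc} lists some open questions.

\section{Counting discretized configurations}
\label{sec:count}

The first lemma of this section bounds the mean reward that a stationary field can collect in terms of its Laplacian. The other two provide the rewards that we need on the Larkin scale.

\begin{notation}
The following conventions are used throughout.
\begin{itemize}
\item $c$ and $C$ are positive constants that depend only on $d$, $n$, $\Gamma$ and may change from line to line,
\item $Q_k:=\{-k,\dots,k\}^d$, and $\partial Q_k$ is the set of sites outside $Q_k$ with a neighbor in $Q_k$,
\item $|\cdot|_1$ is the $1$-norm, and $[y]$ is a point of $\Z^n$ nearest to $y\in\R^n$,
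\item $R_i(\eps):=\sup_y\big(|V_i(y)|-\eps|y|\big)\ge0$ for $\eps>0$,
\item for $d=1$, a given $L\in\N$ and a path $w\colon\{s,\dots,t\}\to\R^n$,
$$
D(w):=L\sum_{i=s}^{t-1}|w_{i+1}-w_i|^2,\qquad\norm{w}:=\big(|w_s|^2+D(w)\big)^{1/2}.
$$
\end{itemize}
\end{notation}

We use Dudley's entropy bound and the Borell--TIS concentration inequality for suprema of Gaussian processes~\cite[Theorems 1.3.3 and 2.1.1]{AT}. They show that the supremum of $|V_i|+|\nabla V_i|$ over a cube of fixed size has a Gaussian tail. Summing over cubes gives $\E R_i(\eps)<\infty$.

\begin{lemma}\label{lem:count}
Let $\omega_i$, $i\in\Z^d$, be independent and identically distributed. For $v\colon\Z^d\to\Z^n$ let
$$
X_i(v)=\Xi\big(\omega_i,(v_{i+j})_{|j|_1\le1}\big)
$$
with a measurable function $\Xi\ge0$. Assume that $\E\exp X_0(v)\le2$ for every deterministic $v$. If $v$ is a random $\Z^n$-valued field such that $(\omega_i,v_i)_i$ has a shift invariant law and $\E|v_0|<\infty$, then
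$$
\E X_0(v)\le2+n\log\big(3+2\,\E|\Delta v_0|_1\big).
$$
\end{lemma}

\begin{proof}
For $a>0$ consider
$$
Y_k:=\sum_{w}\exp\Big\{\sum_{i\in Q_k}\big(X_i(w)-a|\Delta w_i|_1\big)\Big\}\prod_{i\in\partial Q_k}(1+|w_i|)^{-n-1},
$$
where $w$ runs through all maps $Q_k\cup\partial Q_k\to\Z^n$. Each component of $w$ is determined by its values on $\partial Q_k$ and its Laplacian in $Q_k$. We may therefore sum freely over these data. For fixed $w$ the variables $X_i(w)$ are independent, and $\sum_{z\in\Z}\e^{-a|z|}\le1+2/a$. Hence
$$
\E Y_k\le\big(2(1+2/a)^n\big)^{|Q_k|}\,C^{|\partial Q_k|}.
$$
Now keep only the term $w=v$ in $Y_k$. By shift invariance and Jensen's inequality,
$$
|Q_k|\big(\E X_0(v)-a\E|\Delta v_0|_1\big)-(n+1)|\partial Q_k|\,\E\log(1+|v_0|)\le\log\E Y_k.
$$
Divide by $|Q_k|$, let $k\to\infty$, and take $a=(1+\E|\Delta v_0|_1)^{-1}$.
\end{proof}

For the rest of this section let $d=1$. A \emph{block} is a set of $L$ consecutive sites. Given a reference path $a\colon\{0,\dots,L\}\to\R^n$, we measure the disorder near $a$ by
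$$
Z(a):=\sup_{w}\max_{1\le k\le L}\frac{\big|\sum_{i=0}^{k-1}V_i(a_i+w_i)\big|+\big|\sum_{i=0}^{k-1}\nabla V_i(a_i+w_i)\big|}{L^{1/2}\,(1+\norm{w})^{1/2}},
$$
where the supremum is over all $w\colon\{0,\dots,L\}\to\R^n$. We write $Z_k(a)$ for the same quantity in the block $\{kL,\dots,(k+1)L-1\}$.

\begin{lemma}\label{lem:block}
We have $\E\exp\{cZ(a)^2\}\le2$ for all $L$ and all deterministic $a$.
\end{lemma}

\begin{proof}
The fields $V_i(a_i+\cdot)$ have the same joint law as the $V_i$, so we may take $a=0$. Let $U_i$ be $V_i$ or one of its first partial derivatives, and put $G(k,w)=L^{-1/2}\sum_{i<k}U_i(w_i)$. This Gaussian process has variance at most $C$, and
$$
\E|G(k,w)-G(k',w')|^2\le\frac CL\Big(|k-k'|+\sum_{i<L}|w_i-w_i'|^2\Big).
$$

Let $\rho\ge1$ and $0<\eps\le1$. Cut the block into at most $\rho/\eps+1$ intervals of at most $m=\lceil\eps L/\rho\rceil$ sites. Given $w$ with $\norm w\le\rho$, replace it on each interval by its first value, rounded to $\eps\Z^n$. The resulting step function $\bar w$ satisfies
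$$
\frac1L\sum_{i<L}|w_i-\bar w_i|^2\le\frac{2m(m-1)}{L^2}D(w)+C\eps^2\le C\eps^2.
$$
We have $|w_0|+\sum_i|w_{i+1}-w_i|\le2\rho$. Hence the first value and the jumps of $\bar w/\eps$ form a list of at most $C\rho/\eps$ integers whose absolute values sum to at most $C\rho/\eps$. There are at most $\e^{C\rho/\eps}$ such lists.

The index set $\{(k,w):\norm w\le\rho\}$ is thus covered by $C\eps^{-2}\e^{C\rho/\eps}$ sets of diameter $C\eps$ in the metric of $G$. Dudley's bound gives $\E\sup_{k,\,\norm w\le\rho}|G|\le C\sqrt\rho$. By the Borell--TIS inequality,
$$
\P\Big\{\sup_{k,\,\norm w\le\rho}|G|>(C+t)\sqrt\rho\Big\}\le2\e^{-ct^2\rho}.
$$
Summing over $\rho=1,2,4,\dots$ shows that $Z(a)$ has a Gaussian tail, uniformly in $L$.
\end{proof}

\begin{lemma}\label{lem:long}
For all $L,\ell\in\N$ there is a random variable $W\ge0$ with $\P\{W>t\}\le\e^{-t}$ for all $t\ge0$, such that every $w\colon\{0,\dots,\ell L\}\to\R^n$ with $|w_0|\le1$ satisfies
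$$
L^{-1/2}\Big|\sum_{i=0}^{\ell L-1}V_i(w_i)\Big|\le\tfrac14D(w)+C(\ell+W).
$$
\end{lemma}

\begin{proof}
We identify a point of $\Z^n$ with a constant path. Put $y_0=0$ and
$$
Y:=\sum_{y_1,\dots,y_{\ell-1}\in\Z^n}\exp\Big\{c\sum_{k=0}^{\ell-1}Z_k(y_k)^2-\sum_{k=0}^{\ell-2}|y_{k+1}-y_k|_1\Big\}.
$$
Lemma~\ref{lem:block} gives $\E Y\le C^\ell$. Let $W$ be the positive part of $\log(Y/\E Y)$. It has the stated tail by Markov's inequality.

Given $w$, take $y_k=[w_{kL}]$ for $k\ge1$, and let $D_k$ be the value of $D$ for the restriction of $w$ to $\{kL,\dots,(k+1)L\}$. The left hand side in the lemma is at most
$$
\sum_kZ_k(y_k)\big(C+D_k^{1/2}\big)^{1/2}\le\sum_kZ_k(y_k)^2+\tfrac18D(w)+C\ell.
$$
Since $|y_{k+1}-y_k|_1\le C(1+D_k^{1/2})$, the definition of $W$ yields
$$
\sum_kZ_k(y_k)^2\le C\sum_kD_k^{1/2}+C(\ell+W)\le\tfrac18D(w)+C(\ell+W).\qedhere
$$
\end{proof}

\section{Application to the evolution problem}
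\label{sec:evol}

We now bound the mean force that the disorder can exert on a stationary field. When $d=1$ and $\sigma\le1$ we fix, here and in section~\ref{sec:line},
\begin{equation}\label{eq:L}
L:=\lfloor\sigma^{-2/3}\rfloor,\qquad\theta:=\sigma L^{3/2}\in[2^{-3/2},1].
\end{equation}

\begin{lemma}\label{lem:force}
Let $u$ be stationary and put $r_i:=\Delta u_i-\sigma\nabla V_i(u_i)+F\nu$. If $\E|u_0|$ and $\E|r_0|$ are finite, then
$$
\E\,\nu\cdot r_0\ge F-\Phi\big(F+\E|r_0|\big)
$$
with $\Phi(b)=C\sigma\sqrt{\log(2+\sigma+b)}$. If $d=1$ and $\sigma\le1$, the same holds with $\Phi(b)=C\sigma^{4/3}(1+\sigma^{-4/3}b)^{2/3}$.
\end{lemma}

\begin{proof}
Write $b=F+\E|r_0|$. Since $\E\Delta u_0=0$, it suffices to show that $\sigma|\E\nabla V_0(u_0)|\le\Phi(b)$.

For the first claim let $X_i(v)$ be the supremum of $c|\nabla V_i|^2$ over the unit cube centered at $v_i$. We apply Lemma~\ref{lem:count} to $v_i=[u_i]$. The number $S=\E|\nabla V_0(u_0)|$ is finite, and $\E|\Delta v_0|_1\le C(1+\sigma S+b)$. Thus
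$$
S^2\le C\log(2+\sigma S+b)\le C\log(2+\sigma+b)+CS,
$$
which gives $\sigma S\le\Phi(b)$.

For the second claim we count on the scale $L$. Put $v_k=[u_{kL}]$, let $a^k$ be the affine path from $v_k$ to $v_{k+1}$ on $\{kL,\dots,(k+1)L\}$, and abbreviate $Z_k=Z_k(a^k)$. Introduce the slopes $p_i=L(u_{i+1}-u_i)$ and
$$
o_k:=\max_{kL\le j<(k+1)L}|p_j-p_{kL-1}|,\qquad b_k:=L^2F+L\sum_{i=kL}^{(k+1)L-1}|r_i|,
$$
so that $\E b_k=L^2b$. The mean of the slopes in the $k$-th block is $u_{(k+1)L}-u_{kL}$, which is within $C$ of $v_{k+1}-v_k$. Therefore
\begin{equation}\label{eq:osc}
\norm{u-a^k}\le C(1+o_k),\qquad|\Delta v_k|_1\le C(1+o_{k-1}+o_k).
\end{equation}
Summing the definition of $r_i$ gives
$$
p_j-p_{kL-1}=\theta L^{-1/2}\sum_{i=kL}^j\nabla V_i(u_i)+L\sum_{i=kL}^j(r_i-F\nu).
$$
Hence $o_k\le CZ_k(1+o_k)^{1/2}+b_k$, and so
\begin{equation}\label{eq:ok}
o_k\le C(1+Z_k^2+b_k).
\end{equation}
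By Lemma~\ref{lem:block} we may apply Lemma~\ref{lem:count} with $X_k(v)=cZ_k^2$, taking for $\omega_k$ the potentials of the $k$-th block. It shows that $m=\E Z_0^2$ is finite. With \eqref{eq:osc} and~\eqref{eq:ok} it gives $m\le C\log(2+m+L^2b)$, and thus $m\le C\log(2+L^2b)$. Finally, by stationarity and the Cauchy--Schwarz inequality,
\begin{align*}
L^2\sigma|\E\nabla V_0(u_0)|&=\theta\,\Big|\E\,L^{-1/2}\sum_{i=0}^{L-1}\nabla V_i(u_i)\Big|\le C\,\E\big[Z_0(1+o_0)^{1/2}\big]\\
&\le Cm^{1/2}(1+m+L^2b)^{1/2}\le C(1+L^2b)^{2/3}.
\end{align*}
The claim follows from~\eqref{eq:L}.
\end{proof}

The velocity bounds follow by combining this lemma with the energy balance.

\begin{proof}[Proof of parts (ii) of Theorems~\ref{thm:main} and~\ref{thm:line}]
A pinned state has $r=0$, so it can exist only if $F\le\Phi(F)$.

Let $u$ be a regular solution and $I(t)=\int_0^t\E|\dot u_0|^2$. Then $\E|u_0(t)|^2\le tI(t)$. Multiply~\eqref{eq:flow} at $i=0$ by $\dot u_0$, integrate in time, and take expectations. By stationarity and $\E V_0(0)=0$,
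\begin{align*}
I(t)&=F\,\E\,\nu\cdot u_0(t)-\sigma\E V_0(u_0(t))-\frac14\sum_{j\sim0}\E|u_j(t)-u_0(t)|^2\\
&\le(F+\sigma\eps)\sqrt{tI(t)}+\sigma\E R_0(\eps)
\end{align*}
for every $\eps>0$. It follows that $I(t)\le(F+\sigma\eps)^2t+2\sigma\E R_0(\eps)$, and hence $\limsup_{t\to\infty}I(t)/t\le F^2$.

Lemma~\ref{lem:force} applies to $u(s)$, with $r=\dot u(s)$, for almost every $s$. Both functions $\Phi$ are increasing and concave, so
$$
\frac{\E\,\nu\cdot u_0(t)}t\ge F-\Phi\Big(F+\sqrt{I(t)/t}\Big).
$$
The lower limit is therefore at least $F-\Phi(2F)$. This is the asserted bound, after enlarging $C$.
\end{proof}

\section{Existence of pinned states in arbitrary dimension}
\label{sec:pin}

We collect three tools and then prove Theorem~\ref{thm:main}(i). The first tool reduces the construction to finite volume. The interior of a cube consists of those sites whose neighbors all lie in the cube.

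\begin{lemma}\label{lem:average}
Let $\Lambda_k$ be cubes whose side lengths tend to infinity. Let $u^k$ be random configurations that vanish outside $\Lambda_k$ and are almost surely metastable in the interior of $\Lambda_k$. If
$$
\sup_k\frac1{|\Lambda_k|}\sum_{i\in\Lambda_k}\E|u_i^k|<\infty,
$$
then a pinned state exists.
\end{lemma}

\begin{proof}
Shift the pair $(V,u^k)$ by an independent uniform site of $\Lambda_k$. This preserves the law of $V$, and the shifted $u^k$ has uniformly bounded first moments at every site. The shifted laws are therefore tight on $(C^1_{\mathrm{loc}}(\R^n)\times\R^n)^{\Z^d}$. Any limit point is shift invariant and satisfies $\E|u_0|<\infty$. For a fixed finitely supported $\varphi$ with $\max_i|\varphi_i|\le1/2$, the event $H(u+\varphi)-H(u)\ge0$ is closed and its probability tends to one. It thus holds almost surely in the limit. Now let $\varphi$ run through a countable dense set.
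\end{proof}

\begin{remark}\label{rem:exist}
The same averaging produces regular solutions. Solve~\eqref{eq:flow} in $Q_k$ with zero initial and boundary values. The energy balance gives, as in section~\ref{sec:evol},
$$
\sum_{i\in Q_k}\int_0^t|\dot u_i|^2\le(F+\sigma)^2t|Q_k|+4\sigma\sum_{i\in Q_k}R_i(1).
$$
So the solution is global, and its randomly shifted versions are tight in the topology of locally uniform convergence. The integrated form of~\eqref{eq:flow} and the bound on $\int_0^t\E|\dot u_0|^2$ pass to the limit.
\end{remark}

The second tool is Lipschitz percolation~\cite[Theorem 1]{DDGHS}, combined with the domination of finitely dependent fields by product measures~\cite[Theorem 0.0]{LSS}.

\begin{lemma}[\cite{DDGHS,LSS}]\label{lem:perc}
There is $\eps_0=\eps_0(d)>0$ with the following property. Suppose that each site of $\Z^d\times\Z$ is open with probability at least $1-\eps_0$, and that the states in any two sets at $\ell^\infty$-distance greater than $3$ are independent. Then, on a possibly enlarged probability space, there is a random $\phi\colon\Z^d\to\N$ such that all sites $(i,\phi(i))$ are open, $|\phi(i)-\phi(j)|\le1$ for $i\sim j$, and $\sup_i\E\phi(i)<\infty$.
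\end{lemma}

The third tool is the Cameron--Martin formula. Let $J\subset\Z^d$ be finite, $z\in\R^n$ and $A>0$, and put $\tilde V_i=V_i-A|J|^{-1/2}\Gamma(\cdot-z)$ for $i\in J$. The law of $(\tilde V_i)_{i\in J}$ has density $\exp\{-A|J|^{-1/2}\sum_{i\in J}V_i(z)-A^2/2\}$ with respect to that of $(V_i)_{i\in J}$. By the Cauchy--Schwarz inequality, every event $\mathcal G$ for these fields satisfies
\begin{equation}\label{eq:CM}
\P\{V\in\mathcal G\}\ge\e^{-A^2}\,\P\{\tilde V\in\mathcal G\}^2.
\end{equation}
We also note that $\Gamma\le1$ and
$$
c_1:=\inf_{|y|\ge1/4}\big(1-\Gamma(y)\big)>0.
$$
Indeed, $\Gamma(y)=1$ with $y\ne0$ would make $V_0$, and hence $\Gamma$, periodic.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We first treat all $\sigma>0$ and $F\le c\sigma\e^{-C/\sigma^2}$. The idea is to minimize $H$ over a set of allowed positions, and to enlarge this set whenever the minimizer comes close to its boundary. Each enlargement has a chance of uncovering a deep well. If $F$ is small, this lowers the minimum faster than the force and the disorder permit, so the process must stop.

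\emph{Step 1: the procedure.} Tile $\R^n$ by closed cubes of side $3$ centered at the points of $3\Z^n$, which we call cells. Two cells are adjacent if they intersect, and a cell counts as adjacent to itself. For each $i\in Q_k$ we keep a set $\A_i$ of open cells, which initially contains only the cell of the origin. Put $N=|Q_k|$. In this proof $H$ stands for the sum of those terms of the energy that involve a site of $Q_k$.

Let $u$ minimize $H$ among the configurations that vanish outside $Q_k$ and have $u_i\in\bigcup\A_i$ for all $i\in Q_k$. For each $i$ choose an open cell $B_i$ containing $u_i$. All choices are made as measurable functions of the potentials on the open cells. If for every $i$ all cells adjacent to $B_i$ are open, we stop. In this case $u$ is metastable in $Q_k$. Otherwise we pick a site $i$ where this fails and consider
$$
q(y):=\frac12\sum_{j\sim i}|y-u_j|^2-F\nu\cdot y=d\,|y-y^*|^2+\text{const}.
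$$
Among the cells adjacent to $B_i$ that are not yet open, we open one whose center $z$ has the smallest value of $q$. Then we repeat. Each $\A_i$ stays connected.

\emph{Step 2: the gain in one step.} Let $M$ be the maximum of $|V_i|$ over the cells adjacent to $B_i$ that were open before the step. We claim that
\begin{equation}\label{eq:q}
q(z)\le q(u_i)+C(1+\sigma M).
\end{equation}
Let $x$ be the center of $B_i$, and let $z^*$ minimize $q$ among the centers of all cells adjacent to $B_i$. Then each coordinate $z^*_m$ is a point of $\{x_m-3,x_m,x_m+3\}$ closest to $y^*_m$. Distinguishing the cases $|y_m^*-x_m|\ge3$ and $|y_m^*-x_m|<3$, we find
$$
(z_m^*-y_m^*)^2\le(y_m-y_m^*)^2-3|y^*_m-x_m|+12\qquad\text{for all }y\in B_i.
$$
Hence $q(z^*)\le q(u_i)-3d|y^*-x|_1+12dn$. If the cell of $z^*$ was not open, then $q(z)\le q(z^*)$ and~\eqref{eq:q} follows. If it was open, the minimality of $u$ gives $q(u_i)\le q(z^*)+2\sigma M$. So $|y^*-x|_1\le C(1+\sigma M)$. This bounds the Lipschitz constant of $q$ on the cells adjacent to $B_i$, and~\eqref{eq:q} follows again.

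Moving $u_i$ to $z$ shows that the step lowers the minimum of $H$ by at least
$$
\sigma\big(-V_i(z)-C/\sigma-CM\big)_+ .
$$
The point $z$ has distance at least $3/2$ from every other cell. Conditionally on everything seen before the step, $V_i(z)$ is therefore standard normal. The conditional mean of the gain is at least $\sigma\psi(C/\sigma+CM)$, where $\psi(s):=\E(V_0(0)-s)_+$ is convex and decreasing, and $\psi(s)\ge c\e^{-s^2}$ for $s\ge0$.

\emph{Step 3: the mean of $M$.} The minimizer may prefer atypical cells, so we count all sets that it could have explored, as for greedy lattice animals~\cite{CGGK}. Put $m_i(B)=\max_B|V_i|$. The cells fall into $2^n$ classes within which these variables are independent. By H\"older's inequality, $\E\exp\sum_{B\in\A}m_i(B)\le C^{|\A|}$ for every finite set $\A$ of cells. There are at most $C^j$ connected sets of $j$ cells that contain the cell of the origin. For a suitable $C$, the sum
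$$
\sum_{\A}\exp\Big\{\sum_{B\in\A}m_i(B)-C|\A|\Big\}
$$
over all such sets thus has mean at most one. If $S_i$ is the positive part of its logarithm, then $\E S_i\le1$ and $\sum_{B\in\A_i}m_i(B)\le C|\A_i|+S_i$ at all times.

Let $\tau$ be the number of steps, truncated at some deterministic $t\in\N$, and let $M_s$ be the value of $M$ in step $s$. A cell contributes to $M_s$ only if it is within two adjacency steps of the cell opened in step $s$, at the same site. This happens at most $5^n$ times. After $\tau$ steps we have $\sum_i|\A_i|=N+\tau$, and so
$$
\E\sum_{s\le\tau}M_s\le C(N+\E\tau).
$$

\emph{Step 4: termination.} Suppose that $\E\tau\ge N$. By Steps 2 and 3 and Jensen's inequality, the mean total decrease of the minimum is at least
$$
\sigma\,\E\sum_{s\le\tau}\psi(C/\sigma+CM_s)\ge\sigma\psi(C/\sigma+C)\,\E\tau\ge\gamma\,\E\tau,\qquad\gamma:=c\sigma\e^{-C/\sigma^2}.
$$
On the other hand, the initial minimum is at most $H(0)$, which has mean zero. Every allowed configuration satisfies $|u_i|\le C|\A_i|$, and thus
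$$
H(u)\ge-C(F+\sigma\eps)(N+\tau)-\sigma\sum_{i\in Q_k}R_i(\eps).
$$
Consequently $\gamma\,\E\tau\le2C(F+\sigma\eps)\E\tau+\sigma N\,\E R_0(\eps)$. For $F\le\gamma/(8C)$ and $\eps=\gamma/(8C\sigma)$ we obtain, in all cases,
$$
\E\tau\le N\max\{1,\,2\sigma\gamma^{-1}\E R_0(\eps)\}.
$$
Letting $t\to\infty$, we see that the procedure stops almost surely. Its final configuration has $N^{-1}\sum_i\E|u_i|$ bounded uniformly in $k$. Lemma~\ref{lem:average} yields a pinned state.

\emph{Step 5: strong disorder.} It remains to gain the factor $\sqrt{\log\sigma}$ for $\sigma$ larger than a constant. Put $A=\frac12\sqrt{\log\sigma}$ and $m=\lceil\sqrt\sigma\,\rceil$. Call $z$ a well of $V_i$ if $V_i(y)\ge V_i(z)+c_1A/2$ whenever $1/2\le|y-z|\le1$. For large $\sigma$, the field $V_i-A\Gamma(\cdot-z)$ has a well at $z$ with probability at least $1/2$. By~\eqref{eq:CM}, $V_i$ has one with probability at least $\sigma^{-1/4}/4$.

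Declare $(i,l)\in\Z^d\times\Z$ open if one of the points $4(lm+j)\nu$, $0\le j<m$, is a well of $V_i$. These events are independent, and their probability tends to one as $\sigma\to\infty$. Lemma~\ref{lem:perc} provides wells $z_i$ with $|z_i-z_j|\le8m$ for $i\sim j$ and $\sup_i\E|z_i|<\infty$.

Minimize the energy of the sites and edges inside $Q_k$ subject to $|u_i-z_i|\le1$. If $|u_i-z_i|\ge1/2$ for some $i$, then moving $u_i$ to $z_i$ changes the energy by at most $-\sigma c_1A/2+Cm+F$. This is negative for large $\sigma$ and $F\le\sigma c_1A/4$. So $|u_i-z_i|<1/2$ for all $i$, the minimizer is metastable in the interior of $Q_k$, and Lemma~\ref{lem:average} applies.
\end{proof}

\section{A pinned line at the Larkin force}
\label{sec:line}

Let $d=1$ and $\sigma\le1$, and let $L$ and $\theta$ be as in~\eqref{eq:L}. We attach the line to traps of length $L$ and let it follow a ground state from each trap to the next. Strong traps are rare, so the connecting segments have to be long. The essential point is that the pull of a segment on its ends does not grow with its length.

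For a path $u$ on $\{s,\dots,t\}$ define
$$
\En(u):=\tfrac12D(u)+\theta L^{-1/2}\sum_{i=s}^{t-1}V_i(u_i).
$$
The energy of this piece of the line, multiplied by $L$, equals
\begin{equation}\label{eq:scaled}
\En(u)-\frac fL\sum_{i=s}^{t-1}\nu\cdot u_i,\qquad f:=FL^2.
\end{equation}
For paths on $\{0,\dots,\ell L\}$ with $|w_0|\le1$, Lemma~\ref{lem:long} gives
\begin{equation}\label{eq:coercive}
\tfrac14D(w)-C(\ell+W)\le\En(w)\le\tfrac34D(w)+C(\ell+W).
\end{equation}
For $|\alpha|,|\beta|\le1$ let $T_\ell(\alpha,\beta)$ be the minimum of $\En(w)$ over such paths with $w_0=\alpha$ and $w_{\ell L}=\beta$. Maxima, minima and oscillations of $T_\ell$ are always taken over $|\alpha|,|\beta|\le1$.

\begin{lemma}\label{lem:ends}
There is a constant $C_0$, depending only on $n$ and $\Gamma$, such that for every $\sigma\le1$ and every integer $\ell_0\ge4$ some $\ell\in\{\ell_0,\dots,2\ell_0\}$ satisfies
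$$
\E\big(\max T_\ell-\min T_\ell\big)\le C_0.
$$
\end{lemma}

\begin{proof}
Put $g_\ell=\E T_\ell(0,0)$. By~\eqref{eq:coercive} and $\E\En(0)=0$ we have $-C\ell\le g_\ell\le0$.

To bound $T_\ell(\alpha,\beta)$ from above, go straight from $\alpha$ to $0$ in the first block, follow an optimal path from $0$ to $0$ in the next $\ell-2$ blocks, and go straight to $\beta$ in the last one. By~\eqref{eq:coercive} for a single block, the two straight pieces have energies bounded, uniformly in $\alpha$ and $\beta$, by a random variable of mean at most $C$. Thus $\E\max T_\ell\le g_{\ell-2}+C$.

Conversely, take a path that realizes $\min T_\ell$, and extend it by one block on each side along straight lines that end at $0$. The potentials in the two new blocks are centered and independent of this path. The extension therefore adds at most $1$ to the mean energy, so that $g_{\ell+2}\le\E\min T_\ell+1$.

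We have shown that $\E(\max T_\ell-\min T_\ell)\le g_{\ell-2}-g_{\ell+2}+C$. The sum of the right hand side over $\ell_0\le\ell\le2\ell_0$ telescopes and is at most $C\ell_0$.
\end{proof}

Next we confine the segments to tubes, so that distant segments become independent. For $K\in\N$ let $T^K_\ell(\alpha,\beta)$ be the minimum as above, restricted to paths with $\max_i|w_i|\le K\ell$. Given $M>0$, we call the potentials $(V_i)_{0\le i<\ell L}$ \emph{good} if
\begin{enumerate}[(a)]
\item $\max T^K_\ell-\min T^K_\ell\le M$, and
\item $\En(w)\ge\max T^K_\ell+2$ for every path with $|w_0|,|w_{\ell L}|\le1$ and $K\ell-1\le\max_i|w_i|\le K\ell$.
\end{enumerate}
This event depends only on the potentials in the ball of radius $K\ell$.

\begin{lemma}\label{lem:good}
There is $K\in\N$, depending only on $n$ and $\Gamma$, such that for $\ell$ as in Lemma~\ref{lem:ends} the potentials are good with probability at least $1-\e^{-\ell}-C_0/M$.
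\end{lemma}

\begin{proof}
Assume that $W\le\ell$. By~\eqref{eq:coercive}, straight paths give $\max T^K_\ell\le3+2C\ell$. A path with $|w_0|\le1$ and $\max_i|w_i|\ge K\ell-1$ has $D(w)\ge(K\ell-2)^2/\ell$, and hence
$$
\En(w)\ge\frac{(K\ell-2)^2}{4\ell}-2C\ell.
$$
For large $K$ this exceeds $5+2C\ell$. Then (b) holds and $T^K_\ell=T_\ell$. Property (a) is now handled by Lemma~\ref{lem:ends} and Markov's inequality.
\end{proof}

We fix this $K$. Now consider a segment from $z$ to $z'$ on $\{s,\dots,s+\ell L\}$, and let $a$ be the affine path joining these points. For $u=a+w$ we have
\begin{equation}\label{eq:shear}
\En(u)=\En^a(w)+\frac{z'-z}{\ell}\cdot(w_{s+\ell L}-w_s)+\tfrac12D(a),
\end{equation}
where $\En^a$ is formed with the sheared potentials $V_i(a_i+\cdot)$. We call the segment good if the sheared potentials are good. They have the same law as the original ones, so Lemma~\ref{lem:good} holds for all $z$ and $z'$.

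Given $M'>0$, we call $z\in\R^n$ a \emph{trap} on $\{s,\dots,s+L\}$ if
$$
\En(z+w)\ge\En(z)+M'\qquad\text{whenever}\quad\tfrac12\le\max_i|w_i|\le1.
$$
This event depends only on $V_s,\dots,V_{s+L-1}$ in the unit ball around $z$.

\begin{lemma}\label{lem:trap}
There are $p>0$ and $L_0$, depending only on $M'$, $n$ and $\Gamma$, such that for $L\ge L_0$ any given point is a trap with probability at least $p$.
\end{lemma}

\begin{proof}
We may take $s=0$ and $z=0$. By Lemma~\ref{lem:block} there is a constant $\zeta$ with $\P\{Z(0)\le\zeta\}\ge1/2$. Let $\tilde\En$ be formed with the potentials $V_i-AL^{-1/2}\Gamma$. On the event $Z(0)\le\zeta$, every $w$ with $\frac12\le\max_i|w_i|\le1$ satisfies
$$
\tilde\En(w)-\tilde\En(0)\ge\Big[\tfrac12D(w)-\zeta\big(2+D(w)^{1/2}\big)^{1/2}-\zeta\Big]+\frac{\theta A}L\sum_{i=0}^{L-1}\big(1-\Gamma(w_i)\big).
$$
The last term is non-negative. The bracket is at least $-C$, and it is at least $M'$ once $D(w)$ exceeds some $D_0=D_0(M')\ge1$.

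Suppose that $D(w)\le D_0$. Put $\delta=1/(16D_0)$ and $L_0=2/\delta$. Since $|w_i-w_j|^2\le|i-j|D(w)/L$, we have $|w_i|\ge1/4$ within distance $\delta L$ of a site where $|w|\ge1/2$. This covers at least $\delta L/2$ of the sites $0,\dots,L-1$. The last term is then at least $\theta Ac_1\delta/2$.

Hence, for $A$ large in terms of $M'$, the origin is a trap for the shifted potentials with probability at least $1/2$. By~\eqref{eq:CM} we can take $p=\e^{-A^2}/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}(i)]
We fix the constants in the following order. With $\eps_0$ from Lemma~\ref{lem:perc}, choose $M$ such that $3C_0/M\le\eps_0/2$. Put
$$
M':=2M+16K+4,
$$
and take $p$ and $L_0$ from Lemma~\ref{lem:trap}. Choose $\ell_0\ge4$ such that $(1-p)^{\ell_0}+3\e^{-\ell_0}\le\eps_0/2$. None of these constants depends on $\sigma$. If $L<L_0$, then $\sigma$ is bounded below and Theorem~\ref{thm:main}(i) gives the result. So let $L\ge L_0$, take $\ell$ from Lemma~\ref{lem:ends}, and assume
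\begin{equation}\label{eq:f}
f=FL^2\le\frac1{8K\ell_0^2},\qquad\text{so that}\quad2fK\ell^2\le1.
\end{equation}
Since $L^{-2}\ge\sigma^{4/3}$, this covers all $F\le\sigma^{4/3}/(8K\ell_0^2)$.

\emph{Step 1: a chain of traps.} Put $P=(\ell+1)L$ and $h=4K\ell$. We divide the line into the trap intervals $I_j=\{jP,\dots,jP+L\}$ and the segment intervals $I_j'=\{jP+L,\dots,(j+1)P\}$. For $(j,k)\in\Z^2$ let $z_{j,k}$ be the first of the points
$$
(kh+4m)\nu,\qquad0\le m<K\ell,
$$
that is a trap on $I_j$, and put $z_{j,k}=kh\nu$ if there is none. Declare $(j,k)$ open if $z_{j,k}$ is a trap and the three segments on $I_j'$ from $z_{j,k}$ to $z_{j+1,k'}$, $|k'-k|\le1$, are good.

Different candidates are traps independently of each other. The points $z_{j,k}$ are independent of the potentials that enter the energies of the segments. Lemmas~\ref{lem:good} and~\ref{lem:trap} thus show that $(j,k)$ is closed with probability at most
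$$
(1-p)^{\ell_0}+3\big(\e^{-\ell_0}+C_0/M\big)\le\eps_0.
$$
The state of $(j,k)$ depends only on the values $V_i(y)$ with
$$
jP\le i<(j+1)P+L,\qquad(k-1)h-K\ell\le\nu\cdot y\le(k+2)h+K\ell.
$$
So the states in sets at distance greater than $3$ are independent, and Lemma~\ref{lem:perc} applies. We obtain traps $z_j=z_{j,\phi(j)}$ that are joined by good segments $a^j$ and satisfy
$$
|z_{j+1}-z_j|\le2h=8K\ell,\qquad\sup_j\E|z_j|<\infty.
$$

\emph{Step 2: a constrained minimizer.} For $J\in\N$ let $u$ minimize~\eqref{eq:scaled} on $\{0,\dots,JP+L\}$ subject to
$$
|u_i-z_j|\le1\ \text{ on each }I_j,\qquad|u_i-a^j_i|\le K\ell\ \text{ on each }I_j'.
$$
By~\eqref{eq:f}, a change of $u$ within these constraints alters the force term by at most $1$ on any one trap interval or segment interval.

Suppose that $\max_{I_j}|u_i-z_j|\ge1/2$. Replace $u$ by $z_j$ on $I_j$. On each adjacent segment, keep the far endpoint and replace $u$ by a path in the tube that minimizes $\En$ for the new endpoints. On $I_j$ the energy~\eqref{eq:scaled} drops by at least $M'-1$. By~\eqref{eq:shear} and (a), on each adjacent segment it rises by at most $M+8K+1$. The total change is at most
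$$
-M'+1+2(M+8K+1)=-1,
$$
which contradicts minimality.

Suppose next that $\max_{I_j'}|u_i-a^j_i|\ge K\ell-1$. Replace $u$ on $I_j'$ by a path in the tube that minimizes $\En$ for the same endpoints. By~\eqref{eq:shear} and (b), the energy drops by at least $2-1>0$. This is again impossible.

Thus every constraint holds with a margin of at least $1/2$, and $u$ is metastable in the interior of $\{0,\dots,JP+L\}$. The constraints also bound $\E|u_i|$ uniformly in $i$ and $J$. Lemma~\ref{lem:average} completes the proof.
\end{proof}

\section{Conclusions}
\label{sec:conc}

We have shown that a smooth Gaussian potential of any strength supports pinned states of an elastic manifold of any dimension and codimension, and that for lines the critical force obeys the Larkin--Ovchinnikov law. The comparison principle is replaced by two ingredients: weighted counts of discretized configurations, and minimization under constraints that turn out to be inactive.

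For $n\ge2$ several questions remain. In dimensions $d=2,3$ the predicted order of $F_c$ is $\sigma^{4/(4-d)}$. Our construction does not reach it, because finitely many traps no longer cut the manifold into independent pieces. It is also open whether $\sigma^{-4/3}F_c(\sigma)$ converges for lines, and whether the motion is ballistic for every $F>F_c$. Finally, we do not know whether a flat initial configuration gets trapped at small positive force. Without an order structure, the existence of a pinned state does not prevent the solution from passing it by.

\end{document}
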